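\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\alt}{alt}

\title{A Continuum Limit for Homotopic Curve Shortening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Convex hull peeling orders a point cloud by repeatedly removing the vertices of its convex hull. Homotopic curve shortening extends this process to nonconvex and self-crossing curves, which are pulled taut among point obstacles and then released at their corners. Avvakumov and Nivasch conjectured that the process converges in Fr\'echet distance to the affine curve-shortening flow, both for a fine square grid and for uniformly random obstacles. We prove both conjectures for as long as the flow has a classical solution. The initial curve may have corners, inflection points and self-intersections. Convergence also persists across finitely many singular times, provided the flow restarts from a curve with corners or ordinary cusps. The proof treats the process as a monotone numerical scheme on an annulus immersed in the plane, with convex layers in the role of test functions. As an application, we find the asymptotic number of steps in which a smooth simple curve collapses.
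\end{abstract}

\section{Introduction}

Many methods for ranking multivariate data repeat a simple geometric operation until the data are exhausted. One of the oldest is convex hull peeling \cite{Barnett}, which removes the vertices of the convex hull at each step. A uniform sample of $n^2$ points in a disc has on the order of $n^{4/3}$ convex layers \cite{Dalal}, and so does the $n\times n$ grid \cite{HL}. The order for grids in higher dimensions was recently found by Yan \cite{Yan}.

The shape of the layers is related to the \emph{affine curve-shortening flow} (ACSF), in which a curve moves with normal velocity equal to the cube root of its curvature. This flow arose in image processing \cite{AGLM,ST}. Angenent, Sapiro and Tannenbaum \cite{AST} extended it to nonconvex curves and proved that smooth simple curves shrink to points. Calder and Smart \cite{CS} proved that the convex layers of random points follow the ACSF. Eppstein, Har-Peled and Nivasch \cite{EHN} conjectured the same for the grid. Rote, R\"uber and Saghafian \cite{RRS} proved this for parabolas with a vertical axis and computed the time constant.

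Avvakumov and Nivasch \cite{AN} observed that peeling is a special case of a process on arbitrary closed curves, which they called \emph{homotopic curve shortening} (HCS). They showed that HCS shares several qualitative properties with the ACSF. For example, disjoint curves remain disjoint, and the total absolute curvature does not increase. Based on experiments, they made two conjectures, one for the grid and one for random obstacles. Each states that HCS, started from a piecewise smooth closed curve that may cross itself, converges to the ACSF in Fr\'echet distance. To our knowledge, neither has been proved for any nonconvex curve.

Our approach comes from the work of Yuan, Calder and Osting \cite{YCO} on PageRank. They read a ranking algorithm on a directed graph as a monotone numerical scheme, check its consistency on test functions, and obtain convergence from the maximum principle, in the tradition of Barles and Souganidis \cite{BS}. This method needs no energy or symmetry, which makes it a natural candidate for HCS.

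Three difficulties arise. First, self-crossing curves have no inside and outside, so there is no order to preserve. We lift the process to an annulus immersed in the plane, where the branches at a crossing are separated, and prove a local comparison principle there. Second, a single step of HCS does not approximate a differential operator. We therefore use whole sequences of convex layers as test functions, much as in the perturbed test function method \cite{Evans}. The results of \cite{CS,RRS} supply enough of these. Third, the flow is singular at inflection points, and no single translation moves a closed curve to one side of itself. We obtain the required uniqueness from area-preserving linear maps that fix selected points of the curve. Finally, a crossing count rules out folds and gives convergence in Fr\'echet distance.

\section{Setup and main results}

Section~\ref{sec:HCS} recalls the process and the two models of obstacles. Section~\ref{sec:main} defines solutions of the flow and states the results.

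\subsection{Homotopic curve shortening}\label{sec:HCS}

Let $P\subset\R^2$ be a locally finite set of \emph{obstacles}. A \emph{$P$-curve} is a closed polygonal curve whose corners lie in $P$. It may cross or retrace itself. Given a closed curve in $\R^2\setminus P$, its \emph{shortest homotopic curve} is the shortest among the uniform limits of curves homotopic to it in $\R^2\setminus P$. Either this is a unique $P$-curve, or the curve \emph{collapses} to a point. The same definition applies to a path that meets $P$ only at its endpoints, which are held fixed. See \cite{AN,HS}.

A visit of a $P$-curve $\gamma$ to an obstacle is \emph{nailed} if $\gamma$ passes straight through the obstacle. One step of HCS \cite{AN} has two parts.
\begin{enumerate}
\item At each visit that is not nailed, cut off the corner by a very short segment. Call the result $\rho$.
\item Split $\rho$ at the nailed visits and replace each piece by its shortest homotopic path. If there are no nailed visits, replace $\rho$ by its shortest homotopic curve. Call the result $\rho^*$.
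\end{enumerate}
The curve $\gamma^+:=\rho^*$ does not depend on the size of the shortcuts once they are small. We iterate $\gamma_{m+1}=\gamma_m^+$ until the curve collapses.

The \emph{convex layers} of a convex set $K$ are defined by $C_0=\conv(P\cap K)$ and by letting $C_{j+1}$ be the convex hull of the obstacles in $C_j$ that are not vertices of $C_j$.

We consider two models. Each consists of a domain $\Omega$, obstacles $P_n$, and a time step $\tau_n$.
\begin{itemize}
\item[(G)] $\Omega=\R^2$, $P_n=n^{-1}\Z^2$, and $\tau_n^{-1}=c_gn^{4/3}$, where
\[c_g=\left(\frac{\pi^2}{2\zeta(3)}\right)^{1/3}\approx1.6012.\]
\item[(R)] $\Omega$ is bounded, open and convex, $P_n$ consists of $\lfloor|\Omega|n^2\rfloor$ independent uniform points of $\Omega$, and $\tau_n^{-1}=c_rn^{4/3}$. Here $c_r$ is the planar peeling constant of \cite{CS}, which is about $1.3$ in experiments.
\end{itemize}
The Fr\'echet distance between closed curves is
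\[d_F(\gamma,\delta)=\inf_\chi\max_{\theta\in S^1}|\gamma(\chi(\theta))-\delta(\theta)|,\]
where $\chi$ ranges over orientation-preserving homeomorphisms of $S^1$.

\subsection{Main results}\label{sec:main}

In any Cartesian coordinates, a graph $y=f(x,t)$ moves by the ACSF exactly when
\begin{equation}\label{eq:ACSF}
f_t=(f_{xx})^{1/3},
\end{equation}
where we take the real cube root. We write $f\in C^{2,1}$ when $f$, $f_t$, $f_x$ and $f_{xx}$ are continuous.

A closed curve is \emph{piecewise smooth} if it consists of finitely many regular $C^1$ arcs, each of class $C^2$ away from its endpoints. A continuous function $f_0$ has a \emph{tip} at $x_0$ if it is $C^1$ in a punctured neighborhood of $x_0$ and, for some $p\in\R$, the product
\[(x-x_0)(f_0'(x)-p)\]
has a constant nonzero sign there. Corners are tips. So are ordinary cusps such as $|x|^{2/3}$, and so are points of nonzero curvature.

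\begin{definition}[Solutions]\label{def:sol}
A continuous map $\delta:S^1\times[T_0,T_1)\to\R^2$ is a \emph{classical solution} if $\delta(T_0):=\delta(\cdot,T_0)$ is piecewise smooth and the following holds. Near each $(\theta_0,t_0)$ there are Cartesian coordinates in which
\[\delta(\theta,t)=\big(x(\theta,t),f(x(\theta,t),t)\big),\]
where $x$ is strictly monotone in $\theta$, $f$ is continuous, and:
\begin{enumerate}
\item[(i)] for $t>T_0$, the function $f$ is $C^{2,1}$ and satisfies \eqref{eq:ACSF};
\item[(ii)] if $t_0=T_0$, then $f(\cdot,T_0)$ is $C^1$ when the unit tangent of $\delta(T_0)$ is continuous at $\theta_0$, and has a tip at $x(\theta_0,T_0)$ otherwise.
\end{enumerate}
A \emph{solution} on $[0,T)$ is a $d_F$-continuous family of closed curves that is a classical solution on each interval $[T_i,T_{i+1})$ of a finite partition of $[0,T)$.
\end{definition}

The unit tangent of a classical solution is automatically continuous up to time $T_0$, away from the corners and cusps of $\delta(T_0)$. We prove this in Appendix~\ref{app}.

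\begin{theorem}[Continuum limit for HCS]\label{thm:main}
Consider model \textup{(G)} or \textup{(R)}. Let $\delta$ be a solution on $[0,T)$ with values in $\Omega$, and let $\gamma_0^n$ be $P_n$-curves with $d_F(\gamma_0^n,\delta(0))\to0$. Then for every $T'<T$, the HCS iterates $\gamma_m^n$ exist for $m\tau_n\le T'$ when $n$ is large, and
\begin{equation}\label{eq:main}
\lim_{n\to\infty}\ \max_{0\le m\tau_n\le T'}d_F\big(\gamma_m^n,\delta(m\tau_n)\big)=0.
\end{equation}
The hypothesis on $\gamma_0^n$ is satisfied by the shortest curve homotopic to $\delta(0)$. In model \textup{(R)}, these statements hold almost surely, simultaneously for all $\delta$ and all choices of $\gamma_0^n$.
\end{theorem}

If $\delta(0)$ passes through obstacles, its homotopy class is defined by any perturbation of size $o(1)$ that avoids them.

\begin{remark}
The conjectures of \cite{AN} are the convergence \eqref{eq:main} at a fixed time, starting from the shortest homotopic curve. Like the conjectures, Theorem~\ref{thm:main} takes the flow as given. For a smooth simple curve, the flow exists until the curve shrinks to a point \cite{AST}, so the theorem covers the whole evolution. A self-crossing curve may become singular earlier, for instance when a loop collapses. The theorem continues to apply if the flow restarts as in Definition~\ref{def:sol}. We do not prove that such a restart is always possible.
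\end{remark}

\begin{remark}
When $\gamma_0^n$ is a convex polygon, HCS is convex hull peeling, which is the setting of \cite{CS,EHN,RRS}. Our concern is the passage to nonconvex and self-crossing curves. The only facts about the speed of peeling that we use are the result of \cite{RRS} for parabolas and the result of \cite{CS} for ellipses.
\end{remark}

The proof uses the obstacles only through one property. Let $b,b^+$ be piecewise linear functions on $[-r,r]$ whose graphs have their corners at obstacles. We call $(b,b^+)$ a \emph{convex peeling pair} if both functions are convex, $b\le b^+$, and
\begin{equation}\label{eq:pair}
\{(x,y)\in P:\ |x|<r,\ b(x)\le y<b^+(x)\}=\{\text{corners of }b\}.
\end{equation}
A \emph{concave peeling pair} is a pair that becomes a convex peeling pair when the coordinates are rotated by the angle $\pi$.

\begin{definition}[Consistent obstacles]\label{def:cons}
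Let $\Omega$ be open and $\tau_n\to0$. The sequence $(P_n,\tau_n)$ is \emph{consistent} in $\Omega$ if the following holds for all Cartesian coordinates with origin in $\Omega$, all $p\in\R$ and all $k>0$. There are $r>0$ and a smooth solution $\beta$ of \eqref{eq:ACSF} on $[-r,r]^2$ with
\[\beta(0,0)=0,\qquad\beta_x(0,0)=p,\qquad\beta_{xx}(0,0)=k,\]
and for large $n$ there are functions $b_j^n$, $|j\tau_n|\le r$, such that consecutive ones form convex peeling pairs for $P_n$ and
\[\max_{|x|\le r,\ |j\tau_n|\le r}|b_j^n(x)-\beta(x,j\tau_n)|\to0.\]
\end{definition}

Rotating the coordinates gives the same statement for $k<0$, with concave peeling pairs.

\begin{theorem}[Consistency implies convergence]\label{thm:general}
The conclusions of Theorem~\ref{thm:main} hold for every sequence $(P_n,\tau_n)$ that is consistent in $\Omega$.
\end{theorem}

As an application, we obtain the running time of the process.

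\begin{corollary}[Number of steps]\label{cor:life}
In Theorem~\ref{thm:main}, suppose that $\delta(t)$ shrinks to a point of $\Omega$ as $t\to T<\infty$. Then the number of steps before $\gamma_0^n$ collapses is $(1+o(1))\,c\,T n^{4/3}$, where $c=c_g$ in model \textup{(G)} and $c=c_r$ in model \textup{(R)}. In particular, this holds for every smooth simple initial curve in $\Omega$.
\end{corollary}

\subsection{Outline}

Section~\ref{sec:cons} lifts HCS to an immersed surface and proves that it is monotone and consistent there. Section~\ref{sec:conv} proves a uniqueness result for the limit and then Theorems~\ref{thm:main} and~\ref{thm:general} and Corollary~\ref{cor:life}.

\section{Monotonicity and consistency}\label{sec:cons}

Throughout this section, $\Sigma$ is a surface without boundary and $\Pi:\Sigma\to\Omega$ is a local homeomorphism. We give $\Sigma$ the flat metric pulled back by $\Pi$, and call the points of $\Pi^{-1}(P)$ obstacles. A curve in $\Sigma$ and its projection are denoted by the same letter.

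Fix a compact set $\Sigma_0\subset\Sigma$ and a Delaunay triangulation of $P$. We assume that $\eps>0$ has two properties. Each ball of radius $2\eps$ centered in $\Sigma_0$ is mapped isometrically onto a disc. These discs are covered by triangles, and all triangles meeting them have diameter less than $\eps/2$.

For consistent obstacles we may take $\eps=\eps_n\to0$. Indeed, $b_0^n$ converges to a function that is strictly convex near $0$, so it has corners tending to the origin. Hence every open disc in $\Omega$ meets $P_n$ for large $n$. Since circumdiscs of Delaunay triangles are empty, the triangles meeting a given compact subset of $\Omega$ become uniformly small, and they cover it.

\subsection{Lifting one step}

We use the standard description of shortest homotopic paths by a triangulated covering space \cite{HS}. Remove the vertices of the triangulation, pass to the universal cover, and put the vertices back. This gives a complex $M$ of Euclidean triangles glued along edges in the pattern of a tree. With its length metric, $M$ is a CAT(0) space, and the triangles of any subtree form a convex set \cite[Chapter II.11]{BH}.

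Let $\rho$ be a closed polygonal curve that meets $P$ only at finitely many nailed visits. Each piece of $\rho$ lifts to a path $\tilde\rho$ in $M$. The corresponding piece of $\rho^*$ is the projection of the geodesic $\tilde\rho^*$ with the same endpoints.

If there are no nailed visits, which we call the \emph{closed case}, then $\tilde\rho$ is a bi-infinite path invariant under a deck transformation $g$. The curve collapses if $g$ fixes a point. Otherwise $\tilde\rho^*$ is the axis of $g$, that is, its invariant geodesic line. The axis is unique, because two axes would bound a flat strip whose central line would project to a closed straight line in the plane. It lies in every nonempty complete convex $g$-invariant set \cite[Chapter II.6]{BH}.

For each piece, let $N\subset M$ be the union of the triangles that contain a non-vertex point of $\tilde\rho$. These triangles form a subtree, so $N$ is convex and contains $\tilde\rho^*$.

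\begin{lemma}[Lifting]\label{lem:lift}
Suppose $\rho$ is a closed curve in $\Sigma$ lying within $\eps/2$ of $\Sigma_0$. Then each projection $N\to\R^2$ lifts to a map $N\to\Sigma$ that sends $\tilde\rho$ to the given piece, and whose image lies within $\eps/2$ of $\rho$. Unless it collapses, $\rho^*$ lifts to a closed curve in $\Sigma$ homotopic to $\rho$. It does not collapse if $\rho$ is noncontractible in $\Sigma$.
\end{lemma}
\begin{proof}
The triangles met by the piece at non-vertex points lift to $\Sigma$ along it. Glue these lifted triangles along their common edges, remove the vertices, and take the universal cover. The result is a tree of triangles, and it maps to $M$ by a locally injective map of trees. Such a map is injective. With the vertices restored, its image contains $N$, and inverting it gives the required map $N\to\Sigma$. In the closed case this map is $g$-invariant.

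Since $N$ is simply connected, the images of $\tilde\rho$ and $\tilde\rho^*$ are homotopic in $\Sigma$, with fixed endpoints or as closed curves. If $g$ fixes a point of $M$, it also fixes the nearest point of $N$, and then $\rho$ is contractible in $\Sigma$.
\end{proof}

Thus, for a $P$-curve $\gamma\subset\Sigma_0$, we may regard $\gamma^+$ as a curve in $\Sigma$. Both $\gamma^+$ and the images of the sets $N$ lie within $\eps$ of $\gamma$. In the rest of this section we assume that the curve does not collapse.

Each $N$ is then a triangulated closed disc or, in the closed case, a locally finite triangulated strip. Its interior contains no obstacles, and it contains all of $\tilde\rho$ except the endpoints. A \emph{chord} is a straight segment whose endpoints lie on $\partial N$ and whose relative interior lies in the interior of $N$. A chord is a geodesic, so it cuts $N$ into two closed convex parts. Consequently, a locally finite family of chords with disjoint interiors cuts $N$ into closed convex cells.

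\begin{lemma}[Chords]\label{lem:chord}
\textup{(i)} Every closed convex subset of $N$ containing $\tilde\rho$ contains $\tilde\rho^*$.

\textup{(ii)} If $\tilde\rho^*$ passes from one open side of a chord to the other, then $\tilde\rho$ begins on the first side and ends on the second. In particular, $\tilde\rho$ meets the relative interior of the chord.
\end{lemma}
\begin{proof}
For a path with endpoints, (i) is the definition of convexity. In the closed case, intersect the set with all its translates by powers of $g$ to obtain a closed convex invariant set.

For (ii), convexity of the two closed parts shows that $\tilde\rho^*$ lies on the first open side at all earlier times and on the second at all later times. The paths $\tilde\rho$ and $\tilde\rho^*$ have the same endpoints. In the closed case they stay a bounded distance apart while the chord is compact, so their tails lie on the same sides.
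\end{proof}

Taking $\Sigma=\Omega$ and cutting $N$ along the preimage of a line that misses $\rho$, we see from (i) that
\begin{equation}\label{eq:hull}
\gamma^+\subset\conv\gamma.
\end{equation}

\subsection{Monotonicity}

Let $Q=[-r,r]\times[-h,h]$ be a rectangle in a Cartesian chart of $\Sigma$. For $b:[-r,r]\to(-h,h)$, put
\[F(b)=\{(x,y)\in Q:y<b(x)\},\qquad \Phi(b)=\{(x,y)\in\partial Q:y\le b(x)\}.\]
The next lemma is a local counterpart of the theorem in \cite{AN} that disjoint curves remain disjoint. It makes no assumption on the shape of $\gamma$ above the barrier.

\begin{lemma}[Local comparison]\label{lem:comp}
Let $(b,b^+)$ be a convex or concave peeling pair with values in $(-h,h)$. Let $\gamma\subset\Sigma_0$ be a $P$-curve that misses $F(b)$ and has distance greater than $\eps$ from $\Phi(b)\cup\Phi(b^+)$. Then $\gamma^+$ misses $F(b^+)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:lift}, the images of the sets $N$ miss $\Phi(b)\cup\Phi(b^+)$.

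\emph{The convex case.} The region above $b$ is convex, so $\rho$ misses $F(b)$ when the shortcuts are small. Suppose $\gamma^+$ meets $F(b^+)$. Then there is an affine function $\ell\le b^+$ such that $\ell(x)-y$ has a positive maximum on $\gamma^+\cap Q$. Among the maximizers, let $z$ have the largest $x$-coordinate. The point $z$ is interior to $Q$. At a visit of $\gamma^+$ to $z$, both edges issuing from $z$ lie in the closed half-plane above the line through $z$ parallel to the graph of $\ell$, and they are not opposite to each other. In particular, $z$ is a corner of $\gamma^+$ and hence an obstacle.

By \eqref{eq:pair}, either $z$ lies strictly below $b$ or it is a corner of $b$. In neither case can $\gamma$ pass straight through $z$. So the visit is not an endpoint of a piece, and it corresponds to a vertex $\tilde z$ of some $N$ through which the geodesic $\tilde\rho^*$ passes. The angle between its two edges, measured in $N$, is at least $\pi$. Given the directions of the edges, this angle contains the downward vertical direction in its interior.

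Follow that direction from $\tilde z$ until it first reaches $\partial N$. We obtain a chord with the two edges on opposite sides. By Lemma~\ref{lem:chord}(ii), $\tilde\rho$ meets its relative interior. The image of the chord descends from $z$ and cannot reach the bottom of $Q$, so this relative interior maps into $F(b)$. This contradicts the fact that $\rho$ misses $F(b)$.

\emph{The concave case.} Now $b^+\le b$, and the corners of $b$ lie strictly above $b^+$. We first check that $\rho$ misses $F(b^+)$. A small shortcut could enter this set only at a corner of $\gamma$ on the graph of $b^+$. Such a point lies on the graph of $b$ as well, and it is not a corner of $b$. Near it the complement of $F(b)$ is a half-plane, which contains the shortcut.

The corners of $b^+$ are obstacles, and the endpoints of its graph lie outside the image of $N$. Hence the preimage of this graph in the interior of $N$ is a locally finite disjoint union of open chords. Each has the preimage of $F(b^+)$ adjacent to it on exactly one side, so $\tilde\rho$ crosses none of them. Thus $\tilde\rho$ lies in a single closed cell whose image misses $F(b^+)$. By Lemma~\ref{lem:chord}(i), so does $\tilde\rho^*$.
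\end{proof}

We also need to control the order in which a curve visits different places. A \emph{cut} is an open straight segment in $\Sigma$ that is closed as a subset of $\Sigma$ and contains no obstacle. For disjoint cuts $A$ and $B$, let $\alt(\gamma;A,B)$ be the largest $j$ such that $\gamma$ visits $A,B,\dots,A,B$ in cyclic order, with each letter occurring $j$ times. The following statement is in the spirit of the intersection bounds in \cite{AN} and of the lap number principle \cite{Matano}.

\begin{lemma}[No new folds]\label{lem:alt}
In the setting of Lemma~\ref{lem:lift}, $\alt(\rho^*;A,B)\le\alt(\rho;A,B)$. Hence $\alt(\gamma^+;A,B)\le\alt(\gamma;A,B)$ for every $P$-curve $\gamma\subset\Sigma_0$.
\end{lemma}
\begin{proof}
The preimage of $A\cup B$ in $N$ consists of disjoint chords containing no vertices. The geodesic $\tilde\rho^*$ turns only at vertices, so it crosses transversally each of these chords that it meets. By Lemma~\ref{lem:chord}(ii), $\tilde\rho$ meets the same chords. Each of them separates the beginning of $\tilde\rho$ from the next one, so the first hitting times occur in the same order. In the closed case these times are compatible with $g$. Concatenating the pieces proves the first inequality. The second follows because small shortcuts stay away from $A\cup B$.
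\end{proof}

\subsection{Consistency}

We first verify Definition~\ref{def:cons} for the two models, using the following published results.

\begin{itemize}
\item \cite[Theorem 1]{RRS}. In model (G), let $K$ be the region above the parabola $y=ax^2/2+bx+c$, where $a>0$. For each $t>0$, the vertical distance between the boundary of $C_{\lfloor t/\tau_n\rfloor}$ and the parabola $y=ax^2/2+bx+c+ta^{1/3}$ tends to zero.

\item \cite[Theorem 1.2]{CS}, for an ellipse and constant density. Let $K$ be the region inside an ellipse, and let $u(z)$ be the time at which the ACSF of $\partial K$ reaches $z$. For a Poisson process of intensity $n^2$ in $K$, let $h_n(z)$ be the number of convex layers containing $z$ in their interior. For every $\eta>0$, the probability that $\sup_K|n^{-4/3}h_n-c_ru|>\eta$ decays faster than any power of $n$.
\end{itemize}

\begin{proposition}\label{prop:models}
Model \textup{(G)} is consistent, and model \textup{(R)} is almost surely consistent.
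\end{proposition}
\begin{proof}
Let $C\supset C^+$ be consecutive layers whose projections to the $x$-axis contain $[-r,r]$ in their interiors, and whose lower boundaries over $[-r,r]$ are the graphs of $b$ and $b^+$. An obstacle with $b(x)\le y<b^+(x)$ lies in $C\setminus C^+$, so it is a vertex of $C$. There is a point of $C$ directly above it, so it is a corner of $b$. Conversely, no corner of $b$ belongs to $C^+$. Thus $(b,b^+)$ is a convex peeling pair.

It remains to find a convex set whose layers converge to a smooth flow that has, at some positive time, a prescribed point, inner normal and positive curvature. The lower boundaries of the layers then converge uniformly near that point. The convergence is locally uniform in time because the layers are nested, and shifting the index gives the functions $b_j^n$.

In model (G), one of the four directions of the grid axes has positive inner product with the prescribed normal. A parabola opening in that direction can match the point, normal and curvature. Translate it backwards along its axis for one unit of time and apply the result of \cite{RRS}.

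In model (R), a Poisson process of intensity $n^2$ in $\Omega$ has exactly $\lfloor|\Omega|n^2\rfloor$ points with probability at least $c/n$. Conditioning on this event transfers the estimate of \cite{CS} to $P_n\cap K$. By the Borel--Cantelli lemma, $\tau_nh_n\to u$ uniformly, almost surely, for every ellipse in a countable dense family of ellipses compactly contained in $\Omega$. Layers are monotone under inclusion of point sets, so approximation from inside and outside extends this to all ellipses compactly contained in $\Omega$.

An ellipse with semiaxes $a$ and $\kappa a^2$ has curvature $\kappa$ at the ends of the second axis. Hence arbitrarily small ellipses match the prescribed data. Ellipses shrink homothetically under the ACSF, so we may take for $K$ the dilation of such an ellipse by a factor of two about its center.
\end{proof}

We now pass to the limit in Lemma~\ref{lem:comp}. The resulting condition is a local form of Ilmanen's definition of weak set flows by avoidance \cite{Ilmanen}.

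\begin{definition}
A compact set $Z\subset\Sigma\times\R$ has the \emph{avoidance property} at $(\bar z,\bar t)\in Z$ if the following holds in all Cartesian coordinates centered at $\bar z$. Whenever $\psi\in C^{2,1}$ satisfies $\psi(0,\bar t)=0$ and
\begin{equation}\label{eq:touch}
y\ge\psi(x,t)\quad\text{for all }(x,y,t)\in Z\text{ near }(\bar z,\bar t)\text{ with }t\le\bar t,
\end{equation}
we have $\psi_t\ge(\psi_{xx})^{1/3}$ at $(0,\bar t)$.
\end{definition}

We write $Z_t=\{z:(z,t)\in Z\}$.

\begin{theorem}[Consistency of HCS]\label{thm:cons}
Let $(P_n,\tau_n)$ be consistent. For each $n$, let $\gamma_m^n$, $m_n^0\le m\le m_n^1$, be successive lifted HCS iterates, all but possibly the last contained in $\Sigma_0$. Suppose that $m_n^0\tau_n\to t_0$, that $m_n^1\tau_n$ is bounded, and that the first curves accumulate only in a compact set $\Gamma$. Let $Z$ be the set of all subsequential limits of points
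\[(z_n,m_n\tau_n),\qquad z_n\in\gamma^n_{m_n},\quad m_n^0\le m_n\le m_n^1.\]
Then $Z$ is compact and has the avoidance property at each of its points outside $\Gamma\times\{t_0\}$.
\end{theorem}
\begin{proof}
The set $Z$ is closed and lies in the product of $\Sigma_0$ with a bounded interval, so it is compact. Suppose that \eqref{eq:touch} holds at a point $(\bar z,\bar t)\notin\Gamma\times\{t_0\}$, and that $\psi_t<(\psi_{xx})^{1/3}$ there. Choose $k\ne0$ with
\[\psi_t(0,\bar t)^3<k<\psi_{xx}(0,\bar t).\]
Take $\beta$ from Definition~\ref{def:cons} with this $k$ and $p=\psi_x(0,\bar t)$, and translate it in time so that it is centered at $\bar t$. Then $\beta_t=k^{1/3}>\psi_t$ at $(0,\bar t)$. By Taylor's formula, for small $r$,
\begin{equation}\label{eq:strict}
\beta<\psi\quad\text{on }\big([-r,r]\times[\bar t-r,\bar t]\big)\setminus\{(0,\bar t)\}.
\end{equation}

Choose $h$ and then $r$ so small that \eqref{eq:touch} applies on $Q\times[\bar t-r,\bar t]$, where $Q=[-r,r]\times[-h,h]$, and that $|\beta|<h/2$ for $|x|,|t-\bar t|\le2r$. If $\bar t>t_0$, we also require $\bar t-r>t_0$ and put $m_n'=\lfloor(\bar t-r)/\tau_n\rfloor$. If $\bar t=t_0$, we require $Q\cap\Gamma=\emptyset$ and put $m_n'=m_n^0$.

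Let $\beta^\sigma(x,t)=\beta(x,t+\sigma)$, where $\sigma$ is small and has the sign of $k$. Then $\beta^\sigma(0,\bar t)>0$. By \eqref{eq:strict}, we still have $\beta^\sigma<\psi$ on the three sides $x=\pm r$ and $t=\bar t-r$. After shifting indices, Definition~\ref{def:cons} gives peeling pairs $(b_m^n,b_{m+1}^n)$ with $b_m^n-\beta^\sigma(\cdot,m\tau_n)\to0$ uniformly.

Pass to a subsequence with $z_n\in\gamma_{m_n}^n$ and $(z_n,m_n\tau_n)\to(\bar z,\bar t)$. For $\bar t-r\le t\le\bar t$, the set $Z_t$ misses $\Phi(\beta^\sigma(\cdot,t))$. By compactness and the definition of $Z$, there is $c>0$ such that for large $n$
\[\dist\big(\gamma_m^n,\ \Phi(b_m^n)\cup\Phi(b_{m+1}^n)\big)\ge c,\qquad m_n'\le m\le m_n.\]
Also, $\gamma^n_{m_n'}$ misses $F(b^n_{m_n'})$ for large $n$. If $\bar t>t_0$, this follows from the strict inequality at time $\bar t-r$. If $\bar t=t_0$, it follows from $Q\cap\Gamma=\emptyset$.

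Once $\eps_n<c$, Lemma~\ref{lem:comp} and induction show that $z_n$ lies on or above $b_{m_n}^n$. Letting $n\to\infty$ gives $0\ge\beta^\sigma(0,\bar t)$, a contradiction.
\end{proof}

\section{Convergence proofs}\label{sec:conv}

We begin by constructing the surface on which the comparison takes place.

\begin{lemma}[An annulus around the flow]\label{lem:annulus}
Let $\delta$ be a classical solution on $[0,T)$ in $\Omega$, and let $t_*\in[0,T)$. There are a neighborhood $I$ of $t_*$ in $[0,T)$ and a local homeomorphism
\[\Pi:\Sigma=S^1\times(-a,a)\to\Omega\]
that maps each fiber $\{u\}\times(-a,a)$ to a straight segment, with the following property. For $t\in I$, the curves $\delta(t)$ lift continuously to closed curves $\Gamma_t\subset\Sigma$ that pass through each fiber exactly once.
\end{lemma}
\begin{proof}
Let $c(u)$ be a constant speed parametrization of $\delta(t_*)$. Using a partition of unity, choose a smooth vector field $e(u)$ that points strictly to the left of $c$ wherever the tangent is continuous. Near each corner or cusp, take $e$ to be constant and parallel to the $y$-axis of the coordinates in Definition~\ref{def:sol}. Put $\Pi(u,v)=c(u)+ve(u)$.

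Away from corners and cusps, $\Pi$ is $C^1$ with nonzero Jacobian for small $|v|$. Near a corner or cusp it has the form $(x(u),f(x(u),t_*)\pm|e|v)$. So it is a local homeomorphism for small $a$. For $t$ near $t_*$, the curve $\delta(t)$ lifts by uniform closeness. The coordinate $u$ is strictly increasing along the lift. This follows from the graph property near corners and cusps, and from continuity of the tangent elsewhere. The lift winds once around $\Sigma$, which completes the proof.
\end{proof}

In particular, each $\Gamma_t$ is embedded in $\Sigma$, even when $\delta(t)$ crosses itself.

\begin{proposition}[Uniqueness]\label{prop:unique}
In the setting of Lemma~\ref{lem:annulus}, let $[t_0,t_1]\subset I$. Let $Z\subset\Sigma\times[t_0,t_1]$ be compact and have the avoidance property at each of its points outside $\Gamma_{t_0}\times\{t_0\}$. Then $Z_t\subset\Gamma_t$ for all $t\in[t_0,t_1]$.
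\end{proposition}
\begin{proof}
We argue by continuous induction. Step 1 shows that the inclusion holds at time $s$ if it holds on $[t_0,s)$, which includes the case $s=t_0$. Steps 2--4 extend it slightly beyond $s$.

\emph{Step 1: no jumps.} Suppose $Z_s\not\subset\Gamma_s$. Neither component of $\Sigma\setminus\Gamma_s$ is contained in the compact set $Z_s$, so $Z_s$ has a boundary point off $\Gamma_s$. Choose a point outside $Z_s$ very close to that boundary point. The largest open disc about it that misses $Z_s$ touches $Z_s$ at a point $\bar z\notin\Gamma_s$. Near $\bar z$, the set $Z_s$ lies on or above a circular arc $y=\psi_0(x)$ through $\bar z$. By the induction hypothesis, $Z$ has no points near $(\bar z,s)$ with $t<s$. Thus $\psi_0(x)-B(t-s)$ satisfies \eqref{eq:touch} for every $B$. For large $B$ this contradicts the avoidance property.

\emph{Step 2: comparison in a tube.} Assume now that $Z_s\subset\Gamma_s$ and $s<t_1$. We consider times $s\le t\le s+\sigma$ and put
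\[E=E(\sigma)=\max\{\dist(z,\Gamma_t):(z,t)\in Z,\ s\le t\le s+\sigma\},\]
with $E=0$ if the set is empty. By compactness, $E\to0$ as $\sigma\to0$.

A \emph{tube} is a set
\[R=\{(x,y):x_1\le x\le x_2,\ |y-f(x,s)|\le h\}\subset\Sigma\]
around an arc of $\Gamma_s$, in coordinates in which a slightly longer arc of $\Gamma_t$ is the graph of $f(\cdot,t)$ for $t$ near $s$. We take $h$ so small that $R$ meets $\Gamma_s$ only in this arc. For small $\sigma$, the sets $Z_t$ miss the top and bottom of $R$.

Let $\phi$ be continuous on $[x_1,x_2]\times[s,s+\sigma]$ and a $C^{2,1}$ solution of \eqref{eq:ACSF} for $t>s$. Suppose that $y\ge\phi(x,t)$ at all points of $Z_t\cap R$ with $t=s$ or $x\in\{x_1,x_2\}$. We claim that the inequality then holds at all points of $Z_t\cap R$. Otherwise, for small $\nu>0$, the function $y-\phi(x,t)+\nu(t-s)$ has a negative minimum over these points. The minimum is attained in the interior of $R$ at a time $t>s$. Then $\phi-\nu(t-s)$, plus a constant, contradicts the avoidance property. Rotating the coordinates by the angle $\pi$ gives the same principle for $y\le\phi$.

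\emph{Step 3: the error is small near a tip.} Let $q\in\Gamma_s$ be a corner, a cusp, or a point near which $\Gamma_s$ is $C^2$ with nonzero curvature. Use coordinates centered at $q$ in which $f(\cdot,s)$ has a tip. After rotating by the angle $\pi$ if necessary, there are $p$ and $r>0$ such that $G(x,t)=f(x,t)-px$ satisfies
\begin{equation}\label{eq:tip}
G(0,s)=0,\qquad xG_x(x,s)>0\quad\text{for }0<|x|\le2r.
\end{equation}
Fix a tube $R$ over $[-r,r]$. For small $|\lambda|$, define
\[f_\lambda(x,t)=px+(1+\lambda)\,G\big((1+\lambda)x,t\big).\]
This function solves \eqref{eq:ACSF}. Its graph is the image of the graph of $f$ under the area-preserving linear map
\[L_\lambda(x,y)=\left(\frac{x}{1+\lambda},\ \frac{px}{1+\lambda}+(1+\lambda)(y-px)\right),\]
which differs from the identity by $O(|\lambda|)$.

By \eqref{eq:tip}, $f_{-\lambda}\le f\le f_\lambda$ at time $s$ for small $\lambda\ge0$. Moreover,
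\[\partial_\lambda f_\lambda(x,t)=G(\xi,t)+\xi G_x(\xi,t),\qquad \xi=(1+\lambda)x.\]
At $x=\pm r$ this derivative is bounded below by a positive constant, for $(\lambda,t)$ near $(0,s)$. Near $x=\pm r$ the functions $f(\cdot,t)$ are uniformly Lipschitz, so points of $Z_t$ on the two vertical sides of $R$ satisfy $|y-f(x,t)|\le CE$.

Hence, with $\lambda=C'E$ and $\sigma$ small, these points lie between the graphs of $f_{-\lambda}$ and $f_\lambda$. By Step 2, so does every $z\in Z_t\cap R$. The intermediate value theorem gives $\mu\in[-\lambda,\lambda]$ such that $z$ lies on the graph of $f_\mu(\cdot,t)$. Then $L_\mu^{-1}z\in\Gamma_t$, and therefore
\begin{equation}\label{eq:pin}
\dist(z,\Gamma_t)\le C_q\,|z-q|\,E
\end{equation}
for all $z\in Z_t$ in a fixed neighborhood of $q$. Neither $C_q$ nor the neighborhood depends on $\sigma$, once $\sigma$ is small.

\emph{Step 4: closing the estimate.} Choose finitely many points $q_i$ as in Step 3, including all corners and cusps, so that the tangent direction varies by at most $\pi/4$ between consecutive ones. To do so, split the $C^1$ arcs of $\Gamma_s$ into intervals on which the direction varies by at most $\pi/8$. In each interval where the direction is not constant, choose a point of nonzero curvature interior to a $C^2$ arc.

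Let $C_*=\max_iC_{q_i}$. Fix $\eta<1/(3C_*)$ so small that \eqref{eq:pin} applies within distance $\eta$ of each $q_i$. Remove from $\Gamma_s$ a small open arc around each $q_i$, lying within $\eta/3$ of it. Each remaining arc is a graph of slope at most $1$ in absolute value in suitable coordinates. Surround it by a tube with $h<\eta/3$. For small $\sigma$, the slopes of $\Gamma_t$ in and near these tubes are at most $2$ in absolute value, and every point of $Z_t$ lies either in one of the tubes or within $\eta$ of some $q_i$.

By \eqref{eq:pin}, the points of $Z_t$ on the vertical sides of these tubes satisfy $|y-f(x,t)|\le3C_*\eta E$. Step 2, applied to $f\pm3C_*\eta E$, gives the same bound throughout the tubes. Together with \eqref{eq:pin}, this yields $E\le3C_*\eta E$. Hence $E=0$.
\end{proof}

We can now prove the main results.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose first that $\delta$ is classical on $[0,T)$. By compactness, $[0,T']$ splits into finitely many intervals $[t_0,t_1]$, each contained in an interval $I$ from Lemma~\ref{lem:annulus}. It suffices to prove uniform convergence on one such interval, assuming that
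\[d_F\big(\gamma^n_{m_n^0},\delta(t_0)\big)\to0,\qquad m_n^0=\lfloor t_0/\tau_n\rfloor.\]
These first curves lift to closed curves in $\Sigma$ which, suitably parametrized, converge uniformly to $\Gamma_{t_0}$.

\emph{Step 1: the positions converge.} Let $\Sigma_0$ be a compact neighborhood of $\bigcup_{t_0\le t\le t_1}\Gamma_t$. Using Lemma~\ref{lem:lift}, lift the iterates one after another. Stop at the index $\lfloor t_1/\tau_n\rfloor$, or earlier if a lift leaves $\Sigma_0$. All these curves wind once around $\Sigma$, so none collapses.

By Theorem~\ref{thm:cons} and Proposition~\ref{prop:unique}, their limit set satisfies $Z_t\subset\Gamma_t$. Hence for large $n$ no lift leaves $\Sigma_0$, and
\begin{equation}\label{eq:near}
\sup_{t_0\le t\le t_1}\ \max_{z\in\gamma^n_{\lfloor t/\tau_n\rfloor}}\dist(z,\Gamma_t)\to0.
\end{equation}

\emph{Step 2: the parametrizations converge.} All but countably many fibers are cuts for every $P_n$. Given $\eta>0$, choose such fibers $A_1,\dots,A_J$ in cyclic order, with $J\ge3$ and with gaps at most $\eta$ in the coordinate $u$. They divide $\Sigma$ into $J$ strips. For large $n$, uniform closeness to $\Gamma_{t_0}$ gives
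\[\alt(\gamma^n_{m_n^0};A_j,A_{j+1})=1\quad\text{for all }j.\]
By Lemma~\ref{lem:alt}, the later iterates have alternation number at most $1$ as well. Such a curve crosses each strip at most once in the forward direction. Since it winds once around $\Sigma$, it crosses each strip exactly once forwards and never backwards.

The crossings therefore occur in cyclic order, and between the crossings of two adjacent strips the curve stays in their union. Match the part of the curve from the end of crossing $j-1$ to the end of crossing $j$ with the part of $\Gamma_t$ in strip $j$. The $u$-coordinates of matched points differ by at most $2\eta$. The curves $\Gamma_t$ are graphs of an equicontinuous family of functions of $u$. By \eqref{eq:near}, the Fr\'echet distance is thus at most $\omega(\eta)+o(1)$, uniformly in $t$, where $\omega(\eta)\to0$ as $\eta\to0$. This proves \eqref{eq:main} for classical solutions.

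\emph{Step 3: singular times.} Let $T_1$ be a partition time, and suppose that \eqref{eq:main} holds for all $T'<T_1$. By a diagonal argument, there are indices $k_n$ with $k_n\tau_n\to T_1$ such that the convergence is uniform over $m\le k_n$. Since $\delta$ is $d_F$-continuous, $d_F(\gamma_{k_n}^n,\delta(T_1))\to0$.

Steps 1 and 2 used no other information about the initial curves. We may therefore apply them to $\gamma^n_{k_n}$ and the classical solution on $[T_1,T_2)$. The time shift $T_1-k_n\tau_n$ tends to zero, so continuity of $\delta$ gives \eqref{eq:main} for all $T'<T_2$. Induction covers the whole partition.

\emph{Step 4: the initial curve.} Let $\rho_n$ be a polygonal curve avoiding $P_n$ that represents the homotopy class of $\delta(0)$, or of its chosen perturbation, with $d_F(\rho_n,\delta(0))\to0$. Lift it to the annulus at time $0$. By Lemma~\ref{lem:lift}, $\rho_n^*$ winds once around this annulus and lies within $o(1)$ of $\Gamma_0$. By Lemma~\ref{lem:alt}, its alternation number for any fixed pair of the cuts above is at most $1$ for large $n$. The argument of Step 2 gives $d_F(\rho_n^*,\delta(0))\to0$.
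\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Proposition~\ref{prop:models} with Theorem~\ref{thm:general}. In model (R), the event that the obstacles are consistent does not depend on $\delta$ or on the initial curves.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:life}]
Let $S_n$ be the number of steps. Theorem~\ref{thm:main} gives $\liminf\tau_nS_n\ge T$. Suppose that $\tau_nS_n>T+2\eta$ along a subsequence, for some $\eta>0$, and let $z_*$ be the point to which $\delta$ shrinks.

By \eqref{eq:main} at times close to $T$, and then by \eqref{eq:hull}, the curves $\gamma_m^n$ with $T\le m\tau_n\le T+\eta$ converge uniformly to $z_*$. Their limit set is $Z=\{z_*\}\times[T,T+\eta]$. Theorem~\ref{thm:cons}, applied along the subsequence with $\Sigma=\Omega$, gives the avoidance property at $(z_*,T+\eta)$. The test function $\psi(x,t)=x^2$ then yields $0\ge2^{1/3}$, a contradiction. Hence $\tau_nS_n\to T$.

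For a smooth simple curve, the flow shrinks to a point by \cite{AST}. It remains in the convex hull of the initial curve, and hence in $\Omega$, by the maximum principle.
\end{proof}

\section{Conclusion}

We have shown that homotopic curve shortening converges to the affine curve-shortening flow for grid and random obstacles, as conjectured in \cite{AN}, on every time interval where the flow exists in the sense of Definition~\ref{def:sol}. The argument reduces the evolution of a general closed curve to the local behavior of convex layers, so it applies to any other obstacle model for which that behavior is known. It does not give a rate of convergence. It also leaves open whether every self-crossing curve admits a solution, with finitely many singular times, until it shrinks to a point.

\appendix

\section{Continuity of the tangent at the initial time}\label{app}

The following lemma justifies the statement after Definition~\ref{def:sol}. Its proof is the usual zero-counting argument, as in \cite{Matano}.

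\begin{lemma}
Let $f$ be continuous near $(0,0)$ for $t\ge0$, and let it be a $C^{2,1}$ solution of \eqref{eq:ACSF} for $t>0$. If $f(\cdot,0)$ is $C^1$, then $f_x(x,t)\to f_x(0,0)$ as $(x,t)\to(0,0)$.
\end{lemma}
\begin{proof}
Subtracting an affine function of $x$, we may assume that $f(0,0)=f_x(0,0)=0$. Given $\eta>0$, choose $r$ with $|f_x(x,0)|\le\eta$ on $[-r,r]$. Suppose that $f_x(x_1,t_1)>2\eta$ at a point close to $(0,0)$ with $t_1>0$. Consider the solution
\[w(x,t)=f(x,t)-f(x_1,t_1)-2\eta(x-x_1)\]
on the rectangle $[-r,r]\times[0,t_1]$. It is strictly decreasing along the bottom side. If $(x_1,t_1)$ is close enough to $(0,0)$, it is positive on the left side and negative on the right side.

By the weak maximum principle, every component of $\{w>0\}$ or $\{w<0\}$ meets one of these three sides. On the top side, $w$ is negative just to the left of $x_1$ and positive just to the right. We obtain two disjoint paths in the rectangle whose endpoints interlace on its boundary, which is impossible. Thus $f_x\le2\eta$ near $(0,0)$. The same argument applied to $-f$ completes the proof.
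\end{proof}

\end{document}
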